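\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\newcommand{\Pcc}[1]{\ensuremath{\mathsf{P}_{#1}^{cc}}}
\newcommand{\RPcc}[1]{\ensuremath{\mathsf{RP}_{#1}^{cc}}}
\newcommand{\NPcc}[1]{\ensuremath{\mathsf{NP}_{#1}^{cc}}}
\newcommand{\BPPcc}[1]{\ensuremath{\mathsf{BPP}_{#1}^{cc}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\INT}{\mathrm{INT}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\Lift}[2]{\mathrm{Lift}(#1,#2)}
\newcommand{\y}{\overline{y}}

\title{Separating NOF classes NP and BPP by counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
David and Pitassi showed, non-explicitly, that NP is not contained in BPP in
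number-on-forehead communication with up to $\delta\log n$ players, for any
$\delta<1$. We give a short counting proof of their theorem whose only outside
ingredient is Hoeffding's inequality. The proof works for any number of players.
\end{abstract}

\section{Introduction}

The number-on-forehead (NOF) model of Chandra, Furst and Lipton~\cite{cfl} has
$k$ players and $k$ input strings of $n$ bits. Each string is hidden from one
player and visible to the rest, and the players use a common blackboard to
compute a function of all the strings. Lower bounds in this model carry over to
circuits~\cite{hg}, space-bounded computation~\cite{bns} and proof
systems~\cite{bps}.

The classes $\Pcc{k}$, $\RPcc{k}$, $\BPPcc{k}$ and $\NPcc{k}$ collect the
functions that $k$ players can compute with $(\log n)^{O(1)}$ bits
deterministically, with one-sided error, with two-sided error, and
nondeterministically. Beame, David, Pitassi and Woelfel~\cite{bdpw} separated
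$\Pcc{k}$ from $\RPcc{k}$ for up to exponentially many players. Following the
Set-Disjointness bounds of~\cite{ls,ca}, David and Pitassi~\cite{dp} proved that
$\NPcc{k}\not\subseteq\BPPcc{k}$ for $k\le\delta\log n$ and any $\delta<1$. We
give a simpler proof of their theorem, which also removes the restriction on~$k$.

\begin{theorem}[Main Theorem]\label{main-thm}
For every number of players $k=k(n)\ge2$, we have
$\NPcc{k}\not\subseteq\BPPcc{k}$, and hence $\NPcc{k}\ne\RPcc{k}$.
\end{theorem}

The result of~\cite{dp} has been strengthened several times. David, Pitassi and
Viola~\cite{dpv} made the function explicit, and Gavinsky and Sherstov~\cite{gs}
extended the lower bound to Merlin--Arthur protocols for the complement, both for
$k\le\delta\log n$. Sherstov~\cite{sherstov-dd} proved a bound of
$\Omega(\sqrt n/(2^kk))$ for Set-Disjointness itself, which covers $\delta<1/2$,
and Rao and Yehudayoff~\cite{ry} simplified his proof. All of these arguments
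combine a lower bound on polynomial approximation, in the spirit
of~\cite{sherstov-pm}, with a discrepancy estimate in the style of Babai, Nisan
and Szegedy~\cite{bns}. The latter loses a factor exponential in $k$, and we know
of no earlier proof of the separation for $k\ge\log n$. Our proof uses neither
tool. Like that of~\cite{dp}, it does not produce an explicit function.

We keep the functions used in~\cite{dp}. There are $k+1$ players. Player 0 has a
set $x$ on its forehead, the others have strings $\y=(y_1,\dots,y_k)$, and the
task is to decide whether $x$ meets a set $\phi(\y)$, where the table $\phi$ is
chosen at random. Player 0 knows $\phi(\y)$ and everybody else knows $x$, so this
resembles two-player Set-Disjointness. The danger is that players $1,\dots,k$,
each of whom sees almost all of $\y$, might make use of what they know about
$\phi(\y)$. We rule this out by counting. If $x$ is confined to $n/2$ bits, then
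the strategies of these players in a cheap protocol can be described with far
fewer bits than $\phi$ has entries. They therefore cannot be tailored to $\phi$,
and on average over $\y$ they do little better than a single player who knows
only $x$.

Several of the ideas come from earlier work. Keeping $x$ short and counting
protocols is the method of~\cite{bdpw}, where it is applied, by way of a normal
form, to errorless protocols that test whether $x$ equals a function of $\y$. Yang
and Zhang~\cite{yz} and Wang~\cite{wang} transfer two-player lower bounds to the
NOF model, for deterministic and randomized protocols respectively, using the same
kind of composition as we do. Their inner function is explicit, their protocols
are one-way, and their proofs use discrepancy. Wang also optimizes the answer of
the player who sees $\y$ separately for each $\y$, as we will do with that
player's whole strategy. The two-player bound we need is a weak form of a theorem
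of Babai, Frankl and Simon~\cite{bfs}, and we prove it in full. What we add is
Lemma~\ref{lift-lem}, a transfer that applies to unrestricted randomized
protocols.

\section{Definitions and Notation}

\subsection{Communication Complexity}

The \emph{view} of a player is the tuple of all inputs other than its own. A
\emph{deterministic protocol of cost $c$} is a complete binary tree of depth $c$.
Each internal node has an \emph{owner}, who is one of the players, and a
\emph{message function} from the owner's views to $\{0,1\}$. Each leaf is labelled
with an output in $\{0,1\}$. On a given input, the message functions determine a
path from the root to a leaf, and so an output. Requiring the tree to be complete
loses nothing, since a protocol that stops early can be padded with dummy bits.

A \emph{randomized protocol of cost $c$} draws a deterministic protocol of cost
$c$ from some distribution and runs it. For a function $F$ with values in
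$\{0,1\}$, we write $R_{k,\epsilon}(F)$ for the least cost of a $k$-player
randomized protocol that errs with probability at most $\epsilon$ on each input,
and $R_k(F)$ for $R_{k,1/3}(F)$. In a \emph{nondeterministic protocol} the players
are first shown a guess, whose length counts toward the cost, and some guess must
lead to output 1 exactly when $F=1$. A family $(F_n)$, with $n$ bits on each
forehead, is in $\BPPcc{k}$ if $R_k(F_n)\le(\log n)^{O(1)}$. It is in $\RPcc{k}$
if this can be achieved with no error on 0-inputs, and in $\NPcc{k}$ if it has
nondeterministic protocols of cost $(\log n)^{O(1)}$.

For a two-player function $f(x,z)$ we call the player who sees $x$ Alice, and the
player who sees $z$ Bob. Each node on the path to a leaf constrains only $x$ or
only $z$, so the inputs that reach the leaf form a \emph{rectangle} $A\times B$.

\subsection{Notation}

Logarithms are to base 2. We write $[n]=\{1,\dots,n\}$ and identify $n$-bit
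strings with subsets of $[n]$. For $x,z\subseteq[\ell]$, let $\INT_\ell(x,z)$ be 1
if $x\cap z\neq\emptyset$ and 0 otherwise.

From now on there are $k+1$ players, where $k\ge1$. Player 0 has $x$ on its
forehead, and player $i\in[k]$ has $y_i\in\{0,1\}^n$. We let $Y=(\{0,1\}^n)^k$ be
the set of all $\y=(y_1,\dots,y_k)$. As in~\cite{dp}, a \emph{masking function}
$\phi$ maps $Y$ to the $m$-element subsets of $[n]$, and for $x\subseteq[n]$,
\[
\Lift{\OR}{\phi}(x,\y)=\INT_n(x,\phi(\y)).
\]

\subsection{A Tail Bound}

\begin{fact}[Hoeffding~\cite{hoeffding}]\label{hoeffding}
Let $W$ be the average of $N$ independent random variables with values in $[0,1]$.
Then $\Pr[W\le\E[W]-a]\le e^{-2a^2N}$ for every $a>0$.
\end{fact}

\section{Statement of Results}

The Main Theorem rests on the following lower bound.

\begin{theorem}\label{lower-thm}
Let $k\ge1$ and $1600\le m\le n/2$. There is a masking function $\phi$, with
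$m$-element values, such that
\[
R_{k+1}(\Lift{\OR}{\phi})=\Omega(\sqrt m/\log m).
\]
The implied constant is absolute. In particular, it does not depend on $k$.
\end{theorem}

The case $m=n^{(1-\delta)/4}$, $k\le\delta\log n$ gives the bound $n^{\Omega(1)}$
of~\cite[Theorem~3.1]{dp}.

\begin{proof}[Proof of Main Theorem~\ref{main-thm} from Theorem~\ref{lower-thm}]
Write the number of players as $k+1$. For each large $n$, take $\phi$ from
Theorem~\ref{lower-thm} with $m=\lfloor n/2\rfloor$. The resulting family has
randomized complexity $\Omega(\sqrt n/\log n)$, so it lies outside $\BPPcc{k+1}$
and outside its subclass $\RPcc{k+1}$.

To place it in $\NPcc{k+1}$, let the guess be an element $j\in[n]$. Player 0
announces whether $j\in\phi(\y)$, player 1 announces whether $j\in x$, and the
output is 1 if both say yes. This costs $\lceil\log n\rceil+2$ bits.
\end{proof}

\section{Proof of Main Result}

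David and Pitassi~\cite{dp} use the randomness of $\phi$ on $2^k$ entries at a
time. They need $2^k$ random $m$-element subsets of $[n]$ to be nearly disjoint,
which forces $k<\log n$. We use all $2^{kn}$ entries at once, in a single
application of Fact~\ref{hoeffding}.

\subsection{Overview of Proof}

A plain union bound over protocols fails because of player 0. Its strategy in a
protocol of cost $c$ can take about $2^c$ bits to describe for each $\y$, which is
far more than $\phi(\y)$ takes. So we count only the rest of the protocol, which
we call its skeleton, and let player 0 play optimally at each $\y$.

Once the skeleton and $\y$ are fixed, what remains is a two-player protocol in
which Alice speaks for players $1,\dots,k$ and Bob speaks for player 0. The optimal
error at $\y$ depends on the single entry $\phi(\y)$, and a two-player lower bound
says that its expectation is not too small. The entries are independent, so the
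average error is concentrated sharply enough for a union bound over skeletons.

\subsection{Proof of Main Theorem}

Let $f:\{0,1\}^\ell\times\{0,1\}^\ell\to\{0,1\}$, where $\ell\ge1$, and let
$\epsilon>0$. We call $f$ \emph{$(c,\epsilon)$-hard} if there is a distribution
$\mu$ on its inputs under which every deterministic two-player protocol of cost $c$
errs with probability at least $\epsilon$. The first lemma says that a hard
function stays hard when Bob's input is looked up in a suitable table indexed by
$k$ foreheads.

\begin{lemma}[Transfer Lemma]\label{lift-lem}
Let $f:\{0,1\}^\ell\times\{0,1\}^\ell\to\{0,1\}$ be $(c,\epsilon)$-hard, and let
$n\ge\ell+c+2\log(1/\epsilon)+3$. For every $k\ge1$ there is a map
$\psi:Y\to\{0,1\}^\ell$ such that the function $F(x,\y)=f(x,\psi(\y))$ on
$\{0,1\}^\ell\times Y$ satisfies $R_{k+1,\epsilon/2}(F)>c$.
\end{lemma}

The second lemma supplies a hard function. Its proof follows the plan
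of~\cite{bfs}: for independent sets of size about $\sqrt\ell$, a rectangle with few
intersecting pairs must be small. We ask only for polynomially small error, and
this reduces the argument to a union bound.

\begin{lemma}[Two-Player Lemma]\label{two-lem}
For every integer $t\ge40$, the function $\INT_{t^2}$ is $(t,t^{-5})$-hard.
\end{lemma}

Both lemmas are proved in Section~\ref{lemmas-sec}. We first put them together.

\begin{proof}[Proof of Theorem~\ref{lower-thm}]
Let $t=\lfloor\sqrt m\rfloor\ge40$, $\ell=t^2$ and $\epsilon=t^{-5}$. Since
$t^2+t+10\log t+3\le2t^2\le n$, the two lemmas give a map $\psi$ from $Y$ to
subsets of $[\ell]$ such that $F(x,\y)=\INT_\ell(x,\psi(\y))$ has
$R_{k+1,\epsilon/2}(F)>t$.

Enlarge each $\psi(\y)$ to an $m$-element set $\phi(\y)$ by adding elements of
$[n]\setminus[\ell]$, which is possible because $\ell\le m\le n/2$. Then $F$ is the
restriction of $\Lift{\OR}{\phi}$ to inputs with $x\subseteq[\ell]$.

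Take a protocol for $\Lift{\OR}{\phi}$ with error at most $1/3$, run it
$r=\lceil18\ln(2/\epsilon)\rceil=O(\log t)$ times independently, and output the
majority. By Fact~\ref{hoeffding} with $a=1/6$, this computes $F$ with error at
most $e^{-r/18}\le\epsilon/2$. Hence
$R_{k+1}(\Lift{\OR}{\phi})>t/r=\Omega(\sqrt m/\log m)$.
\end{proof}

\begin{note}
The Main Theorem needs nothing more, but quoting a stronger two-player result gives
a tight bound. Kalyanasundaram and Schnitger~\cite{ks} and
Razborov~\cite{razborov} proved that $R_2(\INT_m)=\Omega(m)$. By the minimax
principle~\cite{yao}, $\INT_m$ is then $(\lfloor\alpha m\rfloor,1/3)$-hard for some
constant $0<\alpha\le1/2$ and all large $m$. Using this in place of
Lemma~\ref{two-lem}, with $\ell=m$ and $\epsilon=1/3$, the proof above gives
$\Omega(m)$ in Theorem~\ref{lower-thm}. So for every number of players, some
function has nondeterministic complexity $O(\log n)$ and randomized complexity
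$\Omega(n)$.
\end{note}

\section{Proofs of Lemmas}\label{lemmas-sec}

\begin{proof}[Proof of Lemma~\ref{lift-lem}]
Let $\mu$ be a distribution on pairs $(x,z)$ that witnesses the hardness of $f$.
Let $\nu$ be the distribution of $z$, and for $z$ in its support let $\mu_z$ be the
distribution of $x$ given $z$. Put $N=|Y|=2^{kn}$.

A \emph{skeleton} $\sigma$ is a deterministic protocol of cost $c$ on
$\{0,1\}^\ell\times Y$ with the message functions of player 0 erased. A
\emph{reply} $b$ assigns one bit to each node of $\sigma$ owned by player 0. Let
$\sigma(x,\y,b)$ be the output on input $(x,\y)$ when player 0 writes the bits
prescribed by $b$, and define
\[
\err_\sigma(\y,z)=\min_b\ \Pr_{x\sim\mu_z}\big[\sigma(x,\y,b)\ne f(x,z)\big].
\]
None of this depends on $\psi$, which has yet to be chosen.

\medskip\noindent\emph{The expected error is large.}
Fix $\sigma$ and $\y$, and let Alice and Bob play on the tree of $\sigma$. Alice
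takes the nodes of players $1,\dots,k$. She can evaluate their message functions
because she sees $x$ and $\y$ is a constant. Bob, who sees $z$, takes the nodes of
player 0 and follows a reply that attains the minimum in $\err_\sigma(\y,z)$. This
is a deterministic two-player protocol of cost $c$, so its error under $\mu$ is
\begin{equation}\label{mean-eq}
\E_{z\sim\nu}\big[\err_\sigma(\y,z)\big]\ge\epsilon.
\end{equation}

\medskip\noindent\emph{There are few skeletons.}
Each of players $1,\dots,k$ has $M=2^{\ell+(k-1)n}=2^{\ell-n}N$ possible views, and
$M\ge2^k\ge k+1$. An internal node of a skeleton can be filled in
$1+k2^M\le4^M$ ways, and a leaf in $2\le4^M$ ways. There are fewer than $2^{c+1}$
nodes, so the logarithm of the number of skeletons is at most
\[
2^{c+2}M=2^{c+2+\ell-n}N\le\epsilon^2N/2,
\]
by the assumption on $n$.

\medskip\noindent\emph{Choosing $\psi$.}
Draw the values $\psi(\y)$ independently from $\nu$. For a fixed $\sigma$, the $N$
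variables $\err_\sigma(\y,\psi(\y))$ are independent, lie in $[0,1]$, and have mean
at least $\epsilon$ by~\eqref{mean-eq}. By Fact~\ref{hoeffding}, the probability
that their average is at most $\epsilon/2$ is at most $e^{-\epsilon^2N/2}$. Since
$2^{\epsilon^2N/2}e^{-\epsilon^2N/2}<1$, we can fix $\psi$ so that
\begin{equation}\label{all-eq}
\frac1N\sum_{\y\in Y}\err_\sigma(\y,\psi(\y))>\frac\epsilon2
\qquad\text{for every skeleton }\sigma.
\end{equation}

Now let $\lambda$ be the distribution that picks $\y$ uniformly and then picks $x$
from $\mu_{\psi(\y)}$. Consider any deterministic protocol of cost $c$ on the
inputs of $F$, and let $\sigma$ be its skeleton. Player 0 sees only $\y$, so for
fixed $\y$ its message functions amount to a reply. The error of the protocol given
$\y$ is therefore at least $\err_\sigma(\y,\psi(\y))$, and by~\eqref{all-eq} its
error under $\lambda$ exceeds $\epsilon/2$. By averaging, the same holds for every
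randomized protocol of cost $c$, which must then err with probability more than
$\epsilon/2$ on some input.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{two-lem}]
Let $\ell=t^2$. Under $\mu$, let the $2\ell$ bits of $x$ and $z$ be independent,
each equal to 1 with probability $1/t$. Let $I$ be the set of intersecting pairs.
We claim that every rectangle $Q$ satisfies
\begin{equation}\label{rect-eq}
\mu(Q)\le4\ell^2\,\mu(Q\cap I)+2e^{-t}.
\end{equation}
We may assume that $\mu(Q)>4\ell^2\mu(Q\cap I)$. The sets $x$ and $z$ remain
independent when we condition on a rectangle, so for each $j\in[\ell]$,
\[
\Pr[j\in x\mid Q]\cdot\Pr[j\in z\mid Q]\le\Pr[I\mid Q]<\frac1{(2\ell)^2}.
\]
Thus one of the two events $j\in x$ and $j\in z$ has probability less than
$1/(2\ell)$ given $Q$. Call it $E_j$. By a union bound, at least half of the
measure of $Q$ lies outside all of $E_1,\dots,E_\ell$. Under $\mu$ itself these
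events are independent and each has probability $1/t$. Hence
$\mu(Q)/2\le(1-1/t)^\ell\le e^{-t}$, which proves~\eqref{rect-eq}.

Consider a deterministic protocol of cost $t$ with error $\eta$ under $\mu$. The
sets are disjoint with probability $(1-1/\ell)^\ell\ge1/4$, so the protocol outputs
0 with probability at least $1/4-\eta$. The inputs on which it outputs 0 are
partitioned into at most $2^t$ rectangles, and every intersecting pair among them
is an error. Summing~\eqref{rect-eq} over these rectangles gives
\[
\frac14-\eta\le4t^4\eta+2(2/e)^t\le4t^4\eta+\frac18.
\]
Therefore $\eta\ge1/(32t^4+8)\ge t^{-5}$, as $t\ge40$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bfs} L.~Babai, P.~Frankl and J.~Simon.
Complexity classes in communication complexity theory.
In \emph{Proc.\ 27th FOCS}, pages 337--347, 1986.

\bibitem{bns} L.~Babai, N.~Nisan and M.~Szegedy.
Multiparty protocols, pseudorandom generators for logspace, and time-space
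trade-offs. \emph{J.\ Comput.\ System Sci.}, 45(2):204--232, 1992.

\bibitem{bdpw} P.~Beame, M.~David, T.~Pitassi and P.~Woelfel.
Separating deterministic from randomized multiparty communication complexity.
\emph{Theory of Computing}, 6(9):201--225, 2010.

\bibitem{bps} P.~Beame, T.~Pitassi and N.~Segerlind.
Lower bounds for Lov\'asz--Schrijver systems and beyond follow from multiparty
communication complexity. \emph{SIAM J.\ Comput.}, 37(3):845--869, 2007.

\bibitem{cfl} A.~Chandra, M.~Furst and R.~Lipton.
Multi-party protocols. In \emph{Proc.\ 15th STOC}, pages 94--99, 1983.

\bibitem{ca} A.~Chattopadhyay and A.~Ada.
Multiparty communication complexity of disjointness. arXiv:0801.3624, 2008.

\bibitem{dp} M.~David and T.~Pitassi.
Separating NOF communication complexity classes RP and NP. arXiv:0802.3860, 2008.

\bibitem{dpv} M.~David, T.~Pitassi and E.~Viola.
Improved separations between nondeterministic and randomized multiparty
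communication. \emph{ACM Trans.\ Comput.\ Theory}, 1(2), 2009.

\bibitem{gs} D.~Gavinsky and A.~A.~Sherstov.
A separation of NP and coNP in multiparty communication complexity.
arXiv:1004.0817, 2010.

\bibitem{hg} J.~H{\aa}stad and M.~Goldmann.
On the power of small-depth threshold circuits.
\emph{Computational Complexity}, 1:113--129, 1991.

\bibitem{hoeffding} W.~Hoeffding.
Probability inequalities for sums of bounded random variables.
\emph{J.\ Amer.\ Statist.\ Assoc.}, 58:13--30, 1963.

\bibitem{ks} B.~Kalyanasundaram and G.~Schnitger.
The probabilistic communication complexity of set intersection.
\emph{SIAM J.\ Discrete Math.}, 5(4):545--557, 1992.

\bibitem{ls} T.~Lee and A.~Shraibman.
Disjointness is hard in the multi-party number on the forehead model.
arXiv:0712.4279, 2007.

\bibitem{ry} A.~Rao and A.~Yehudayoff.
Simplified lower bounds on the multiparty communication complexity of disjointness.
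In \emph{Proc.\ 30th CCC}, pages 88--101, 2015.

\bibitem{razborov} A.~A.~Razborov.
On the distributional complexity of disjointness.
\emph{Theoret.\ Comput.\ Sci.}, 106(2):385--390, 1992.

\bibitem{sherstov-pm} A.~A.~Sherstov.
The pattern matrix method. \emph{SIAM J.\ Comput.}, 40(6):1969--2000, 2011.

\bibitem{sherstov-dd} A.~A.~Sherstov.
Communication lower bounds using directional derivatives.
\emph{J.\ ACM}, 61(6), 2014.

\bibitem{wang} C.~Wang.
Randomized lifting for one-way number-on-forehead communication.
arXiv:2609.32542, 2026.

\bibitem{yz} G.~Yang and J.~Zhang.
Deterministic lifting theorems for one-way number-on-forehead communication.
arXiv:2506.12420, 2025.

\bibitem{yao} A.~C.~Yao.
Lower bounds by probabilistic arguments.
In \emph{Proc.\ 24th FOCS}, pages 420--428, 1983.

\end{thebibliography}

\end{document}
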